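\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{MT}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{nota}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathcal T}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{\Large On the Rate of Convergence for Random Circle Packings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The circle packing of a Poisson--Delaunay triangulation of intensity $\lambda$ is known to approximate the Riemann map. We show that the error is at most $\lambda^{-1/2+o(1)}$ in smooth domains and at most a universal negative power of $\lambda$ in arbitrary ones. In the plane, the error multiplied by $\lambda^{1/2}$ converges to a complex Gaussian free field.
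\end{abstract}

\section{Introduction}

Thurston's conjecture that circle packings approximate the Riemann map was proved for the hexagonal lattice in \cite{RS} and for general combinatorics in \cite{HS96}. In those results the domain is filled with tangent circles from the outset, so the graph carries conformal information by design. Stephenson conjectured that chance alone can supply this information: scatter points at random in a domain, keep only the graph of their Delaunay triangulation, pack this graph in the disc, and the Riemann map should reappear. Ivrii and Markovi\'c \cite{IM} proved the conjecture. Their theorem gives no rate, and as far as we know both the size and the nature of the error have remained open. These are the subject of the present work.

For linear elliptic equations with random coefficients the corresponding questions are well understood. There are optimal bounds \cite{GO} and Gaussian limits \cite{MN}, \cite{AKM}; see also \cite{ARST} for random Beltrami equations of bounded distortion. A circle packing, by contrast, solves a nonlinear equation. The distortion of the packing map is unbounded, and its Beltrami coefficient at any one point depends on the entire configuration.

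Our starting point is the method by which Binder, Chayes and Lei \cite{BCL} obtained a rate in Cardy's formula. They replace an approximately holomorphic lattice function by its Cauchy integral, and they control irregular geometry with systems of nested rings. The map from a random triangulation to its packing is far from holomorphic on the lattice scale, but the map between \emph{two packings of the same graph} is nearly so. We apply this to the packings before and after a few points are resampled. The Cauchy integral shows that the change, seen from afar, is a simple pole, and ring systems bound its residue. The total error is thus a sum of many small poles.

This leads to a rate in every bounded simply connected domain, to the exponent $\frac12$ in smooth ones, and to the limit law of the error in the plane. Precise statements are in the Main Theorem below.

\bigskip

Finally, we record the other debts of this paper. Resampling estimates and improvement of regularity across scales are standard in homogenization \cite{GO}, \cite{AS}, and martingale limit theorems based on local changes appear in \cite{PY}. The harmonicity of logarithmic ratios of radii is due to He \cite{He}, and the orthodiagonal structure of a packing is exploited in \cite{GJN}. Our ring estimates are in the tradition of \cite{HS95}, \cite{BK}. Circle packings of a different random model, tree--weighted planar maps, were recently shown to converge in \cite{HY}.

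\section{Preliminaries}

\subsection{The Model Under Consideration}

Let $\omega$ be a Poisson process in $\C$, of intensity one unless otherwise stated, and let $\T$ be its Delaunay triangulation. The circumscribed discs of its triangles are the \emph{Delaunay discs}. The unit squares centered at the points $z_j$ of $\mathbb Z^2$ are called \emph{cells}.

A \emph{packing} whose \emph{nerve} is $\T$, or a part of $\T$, assigns to each vertex $v$ a closed disc of radius $r_v$. The discs have disjoint interiors, adjacent vertices receive tangent discs, and orientation is preserved. The triangles spanned by the centers form the \emph{carrier}. See \cite{St} for the basic theory.

\subsection{The Packing Map}

We list the objects and facts that will be used.

\begin{itemize}
\item[$\circ$] The medians cut each triangle $T$ of $\T$ into six pieces. The corresponding triangle of centers has an incircle, of radius $q_T$, passing through the three points of tangency. Joining the incenter to these points and to the corners gives six right triangles, each with legs $r_v$ and $q_T$ for some $v$. The \emph{packing map} $f$ sends the former pieces affinely to the latter. It is a homeomorphism onto the carrier and takes vertices to centers. It maps each edge into the union of its two discs. We put
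\[ d_f(z,R)=\max_{|y-z|\le R}|f(y)-f(z)|. \]

\item[$\circ$] Where two packings, with maps $f$ and $f'$, have the same nerve, we write $G=f'\circ f^{-1}$ for the \emph{transition map} and $u_v=\log(r'_v/r_v)$. A prime never denotes a derivative. The function $u$ is harmonic for positive conductances (see \eqref{harm}) and so obeys the maximum principle.

\item[$\circ$] For an integer $L$, the \emph{torus of side $L$} is obtained by repeating periodically the points of $\omega$ in a square of side $L$. If the Delaunay discs have diameter less than $L/10$, Thurston's theorem gives a periodic packing of the plane, unique up to similarity. We normalize its map $f_L$, up to an additive constant, by
\[ f_L(z+L)=f_L(z)+L,\qquad f_L(z+iL)=f_L(z)+\tau L . \]
This defines the random modulus $\tau$.

\item[$\circ$] Let $\Omega$ be a bounded simply connected domain, let $o\in\Omega$, and let $\omega$ have intensity $\lambda$. Among the triangles contained in $\Omega$, let $\T_\Omega$ be the edge--connected component at $o$. Since $\Omega$ is simply connected, $\T_\Omega$ is a closed topological disc. It has a packing in the unit disc $\mathbb D$ whose boundary discs are tangent to $\partial\mathbb D$. We center at $0$ the disc of the vertex $v_o$ nearest to $o$, and call the packing map $f_\Omega$. By $H:\Omega\to\mathbb D$ we denote a Riemann map with $H(o)=0$.

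\item[$\circ$] (\emph{Schwarz--Pick lemma} \cite{BS}, \cite[\S2]{He}.) Consider two packings with the same nerve and two open round discs $D,D'$ of the sphere. Let $W$ be the set of vertices whose disc in the first packing lies in $D$, and suppose that $W$ is finite and contains no boundary vertex. Suppose that in the second packing the discs of $W$ and of its neighbors, with the interstices between them, lie in $D'$. Then, for $v\in W$, the hyperbolic radius of the second disc in $D'$ is at most that of the first disc in $D$.

\item[$\circ$] (\emph{Rigidity} \cite{Sch}.) Two packings with the same nerve and with carrier $\C$ differ by a similarity.
\end{itemize}

\begin{MT}
\begin{enumerate}
\item[(i)] Almost surely, exactly one packing with nerve $\T$ satisfies $f(0)=0$ and $f(z)/z\to1$ as $z\to\infty$. For every $\eta>0$, with overwhelming probability as $R\to\infty$,
\[ \sup_{|z|\le R}|f(z)-z|\le R^{\eta}. \]
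\item[(ii)] There is $\sigma\in(0,\infty)$ such that, for every complex $\phi\in C_c^\infty(\C)$ with $\int\phi=0$, the variables
\[ Y_s(\phi)=\int\phi(x)\,\big(f(sx)-sx\big)\,dA(x) \]
converge in law, as $s\to\infty$, to a centered complex Gaussian $Y$ with
\[ \E Y^2=0,\qquad \E|Y|^2=\sigma^2\iint\phi(x)\overline{\phi(y)}\log\frac1{|x-y|}\,dA(x)\,dA(y). \]
Thus the real and imaginary parts of $f(sx)-sx$ converge to two independent Gaussian free fields.
\item[(iii)] There is a universal $\psi>0$ such that, for every bounded simply connected $\Omega$ and compact $\mathcal K\subset\Omega$, with overwhelming probability as $\lambda\to\infty$,
\[ \min_{\vartheta}\ \sup_{\mathcal K}|f_\Omega-e^{i\vartheta}H|\le\lambda^{-\psi}. \]
If $\partial\Omega$ is a $C^2$ curve, this holds for every $\psi<\frac12$.
\end{enumerate}
\end{MT}

\begin{nota}
An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(N^{-p})$ for every $p$, where $N$ is the large parameter at hand. We write $X\lesssim Y$ for $X\le CY$, and $X\asymp Y$ if also $Y\lesssim X$. The constants may depend on fixed data such as $p,\eta,\phi,\Omega,\mathcal K$, but never on the scales. The letter $c$ denotes small positive universal constants. The exponent $\eta$ is arbitrarily small, and in error terms we allow it to be multiplied by a constant from one line to the next.
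\end{nota}

\begin{remark}
At intensity $\lambda$ the map of part (i) becomes $\lambda^{-1/2}f(\lambda^{1/2}x)$. By (ii) its deviation from the identity, tested against a smooth function, has order exactly $\lambda^{-1/2}$. This is the exponent reached in (iii). We do not optimize $\psi$ for rough domains, and we identify the limit law only in the plane.
\end{remark}

\section{Proof of the Main Theorem}

We work first on the torus. There translation invariance forces the mean of $f_L(z)-f_L(0)$ to be linear, so it is enough to show that $f_L$ is concentrated. For this we resample one cell at a time. Away from the cell the old and new packings have the same nerve, and the Cauchy integral shows that their transition map is close to $w+a/(\pi w)$. The residue $a$ is bounded by the area which the vicinity of the cell occupies in the packing (Lemma \ref{pole}).

At first we know only that this area is a polynomially small fraction of the total, and we get a small power saving. Applied at intermediate scales, that saving shows that no cell occupies much more than its share, and a second pass gives the correct exponent (Proposition \ref{torus}). The same residues then furnish the martingale increments for the Gaussian limit. In a domain, the packing of the whole plane serves as an intermediary between $\T_\Omega$ and the disc.

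The argument rests on two technical results, proved in Sections \ref{hol} and \ref{rings}. The first states that transition maps are nearly holomorphic.

\begin{theorem}[Approximate holomorphicity]\label{A}
Fix $M$ and $k$. Consider two packings with the same nerve, the carrier of the first containing $B(w,2s)$. Suppose that $r_v\le\theta s$ and $|u_v|\le M$ on all triangles meeting this ball, where $\theta\le1$. For $b,b_0\in\C$ put
\[ \delta=\theta^k+s^{-1}\sup_{x\in B(w,2s)}|G(x)-bx-b_0| . \]
Then $|\db G|+\big|e^{u}-|b|\big|\lesssim\delta$ on $B(w,s)$, and for every $x\in\C$
\begin{equation}\label{ker}
\int_{B(w,s)}\frac{|\db G(y)|}{|x-y|}\,dA(y)\lesssim\delta\,\theta\sqrt{\log(2/\theta)}\;\frac{s^2}{s+|x-w|}.
\end{equation}
One may always choose $b,b_0$ so that $\delta\lesssim1$.
\end{theorem}

By the Cauchy--Pompeiu formula, $G$ differs in $B(w,s)$ from its Cauchy integral over $\partial B(w,s)$ by $O(\delta\theta^{1/2}s)$. Letting $x\to\infty$ in \eqref{ker} gives $\int_{B(w,s)}|\db G|\lesssim\delta\theta^{1/2}s^2$.

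The second result gives rough control of a packing above a certain scale.

\begin{defn}
Let $\ell_v$ be twice the largest diameter of a Delaunay disc through $v$. The \emph{regularity scale} $R_*(z)$ is the infimum of the $R\ge1$ such that, for all $t\ge R$, the vertices whose stars meet $B(z,t)$ satisfy
\[ \max\ell_v\le c_0t,\qquad \sum\ell_v^2\le C_0t^2 . \]
\end{defn}

\begin{theorem}[Ring systems]\label{B}
For suitable universal $c_0,C_0,C_1$ and $\alpha>0$ the following hold.
\begin{enumerate}
\item $\mathbb P(\sup_{|y-z|\le1}R_*(y)>t)\lesssim t^{-p}$ for every $p$, in the plane and, for $t\le L$, on the torus. This remains true if in any set of cells the Poisson points are replaced by independent configurations of between one and twenty points per cell.
\item Let $R_*(z)\le R\le R'$, and let the nerve of a packing contain $B(z,100R')$. Then $f(B(z,R))\supset B(f(z),c\,d_f(z,R))$, we have $d_f(y,R)\asymp d_f(z,R)$ for $|y-z|\le R$, and
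\[ (R/R')^{1/\alpha}\lesssim d_f(z,R)/d_f(z,R')\lesssim(R/R')^{\alpha}. \]
\item Let $R\ge C_1R_*(z)$, and let the common nerve of two packings contain $B(z,100R)$. Then $e^{u_v}\asymp d_{f'}(z,R)/d_f(z,R)$ at the vertices of the triangle containing $z$.
\item At intensity $\lambda$, let $z\in\T_\Omega$ and suppose that $\dist(z,\partial\Omega)$ and the (rescaled) regularity scale at $z$ are at most $t$. Then $1-|f_\Omega(z)|\lesssim t^\alpha$.
\end{enumerate}
\end{theorem}

The rest of the section is divided as follows:
\begin{itemize}
\item[(a)] the effect of a local change, computed by a Cauchy integral;
\item[(b)] concentration on the torus and the passage to the plane;
\item[(c)] the Gaussian limit;
\item[(d)] the return to the domain $\Omega$.
\end{itemize}

\subsection{The Cauchy--Integral Representation}

Suppose that $R_*\lesssim L^{1/2}$ on the torus. By item 2 of Theorem \ref{B}, $f_L(B(z,L/2))$ contains a ball of radius $\asymp d_{f_L}(z,L)$ about $f_L(z)$, and this ball embeds in the packed torus. Since $L$ is a period, it follows that $d_{f_L}(z,L)\asymp L$ and that $\tau$ lies in a fixed compact subset of the upper half plane.

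Let $\mathcal A=L^2\operatorname{Im}\tau$ be the area of the packed torus, and let $K$ be its Cauchy kernel: the periodic function of mean zero with $\db K=\delta_0-1/\mathcal A$. In this subsection $|z|$ and $|w|$ denote distances to the respective period lattices. We have $|K|\lesssim|w|^{-1}$ and $|\nabla K|\lesssim|w|^{-2}$. Put
\[ \widetilde K(w)=K(w)+(\bar w-w)/\mathcal A . \]
Within distance $O(L)$ of the origin, and at distance $\gtrsim L$ from the other lattice points, $\widetilde K(w)-1/(\pi w)$ has gradient $O(L^{-2})$.

\begin{lemma}\label{pole}
Let two configurations on the torus of side $L$ agree outside $B(0,R_0)$, where $1\le R_0\le L^{1/2}$, and let both satisfy $R_*(z)\le R_0+|z|^{1/2}$ for all $z$. Normalize their packing maps by $f(0)=f'(0)=0$ and put
\[ s_0=d_f(0,R_0),\qquad a=\tfrac i2L^2(\tau'-\tau). \]
Then $|a|\lesssim s_0^2$ and $d_{f'}(0,R_0)\asymp s_0$. There is a constant $b_0=O(s_0)$ such that, for $z\in[-\frac34L,\frac34L]^2$ and $w=f(z)$,
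\[ f'(z)-f(z)=b_0+a\widetilde K(w)+O\Big(\frac{s_0^2}{|w|}\Big(\frac{s_0}{|w|}\Big)^{c}\Big)\qquad\text{if }|w|\ge s_0, \]
while $f'(z)-f(z)=O(s_0)$ if $|w|\le s_0$.
\end{lemma}

\begin{proof}
The two triangulations agree outside $B(0,2R_0)$. For a large constant $C$, items 2 and 3 of Theorem \ref{B} give $e^u\asymp d_{f'}(0,R_0)/s_0$ in the annulus $CR_0\le|z|\le2CR_0$. Since $u$ is periodic, the maximum principle extends this to all $|z|\ge CR_0$. At $|z|=L/2$, item 3 with $R\asymp L$ gives $e^u\asymp1$. Hence $|u|\lesssim1$ for $|z|\ge CR_0$, and $d_{f'}(0,R_0)\asymp s_0$.

The derivative of $G$ is therefore bounded outside a ball of radius $O(s_0)$. We multiply $G$ by a cutoff vanishing on that ball and equal to one outside its double, and make the corresponding change at each lattice point. The new map, still called $G$, is defined everywhere, has $|\db G|\lesssim1$, and takes the periods $L,\tau L$ to $L,\tau'L$. Comparing periods shows that $\int\db G=a$ over the torus, and the Cauchy integral formula reads
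\[ G(w)=w+b_0+a(\bar w-w)/\mathcal A+\Phi(w),\qquad\Phi=K*\db G . \]
Put $X=|a|+\sup_w(|w|+s_0)|\Phi(w)|$, which is finite.

\medskip
\noindent\textbf{Claim.} $X\lesssim s_0^2$.

\medskip
\noindent\emph{Proof of Claim.} Let $s_1$ be a large multiple of $s_0$, to be fixed below, and let $|w|=s\ge s_1$. Suppose that $f(z)\in B(w,s/2)$. By item 2, $d_f(0,|z|)\asymp s$ and $R_0/|z|\lesssim(s_0/s)^\alpha$. The discs of the triangle at $z$ lie in $f(B(z,R_*(z)))$, so their radii are
\[ \lesssim (R_*(z)/|z|)^\alpha s\lesssim(R_0/|z|)^{\alpha/2}s . \]
Thus Theorem \ref{A} applies on $B(w,s/2)$ with $\theta^{1/2}\lesssim(s_0/s)^c$, where we take $c<1$. On this ball $G$ is within $O(X/s)$ of a complex affine map. Choosing $k$ large, we have $\delta\lesssim(X+s_0^2)/s^2$.

By \eqref{ker}, each dyadic annulus of radius $s\ge s_1$ contributes $O((X+s_0^2)(s_0/s)^c)$ to $\int|\db G|$. The region $|w|\le s_1$ contributes $O(s_1^2)$. Hence
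\[ |a|\lesssim s_1^2+(X+s_0^2)(s_0/s_1)^c, \]
and the same bound holds for $s_1|\Phi(w)|$ when $|w|\le2s_1$. For $|w|\ge2s_1$ write
\[ \Phi(w)-aK(w)=\int\big(K(w-x)-K(w)\big)\,\db G(x)\,dA(x). \]
The difference of kernels is $O(|x|/|w|^2)$ when $|x|\le|w|/2$, and $O(|w-x|^{-1}+|w|^{-1})$ otherwise. Summing over annuli, and using \eqref{ker} near $w$, we obtain
\begin{equation}\label{tail}
|\Phi(w)-aK(w)|\lesssim\frac{s_1^3}{|w|^2}+\frac{X+s_0^2}{|w|}\Big(\frac{s_0}{|w|}\Big)^c .
\end{equation}
Altogether $X\lesssim s_1^2+(X+s_0^2)(s_0/s_1)^c$, with a constant independent of $s_1/s_0$. Taking this ratio large proves the claim.\qed

\medskip
Since $G(0)=0$, the claim gives $b_0=O(s_0)$. The lemma now follows from \eqref{tail} when $|w|\ge2s_1$. For smaller $|w|$, both $f(z)$ and $f'(z)$ are $O(s_0)$.
\end{proof}

\subsection{Concentration and the Passage to the Plane}

A superscript $(j)$ will indicate that the points of the $j$th cell have been replaced by an independent copy $\omega'_j$. We use the moment form of the Efron--Stein inequality \cite{BBLM}: for $p\ge2$,
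\begin{equation}\label{ES}
\|X-\E X\|_p\le C_p\Big\|\Big(\sum_j\E\big[\,|X-X^{(j)}|^2\mid\omega\big]\Big)^{1/2}\Big\|_p .
\end{equation}

\begin{prop}\label{torus}
For every $\eta>0$, w.o.p., $|f_L(z)-f_L(0)-z|\le L^\eta$ for all $z\in[-L,L]^2$. In particular $|\tau-i|\le L^{\eta-1}$.
\end{prop}

\begin{proof}
For a deterministic $S\ge1$, let $\mathcal G$ be the event that $R_*(z)\le L^\eta$ and $d_{f_L}(z,L^\eta)\le S$ for all $z$.

\medskip
\noindent\textbf{Claim.} If $\mathcal G$ holds w.o.p., then w.o.p.\ $|f_L(z)-f_L(0)-z|\lesssim L^{2\eta}S$ on $[-L,L]^2$.

\medskip
\noindent\emph{Proof of Claim.} Let $X_z=(f_L(z)-f_L(0))\mathbf 1_{\mathcal G}$, so that $|X_z|\lesssim L$. Put $s_j=d_{f_L}(z_j,L^\eta)$, and let $D_j(z)$ be the distance from $f_L(z_j)$ to $f_L(z)$ in the packed torus. If $\mathcal G$ holds both before and after resampling, Lemma \ref{pole} gives
\[ |X_z-X_z^{(j)}|\lesssim\frac{s_j^2}{s_j+D_j(z)}+\frac{s_j^2}{s_j+D_j(0)} . \]
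By item 2 of Theorem \ref{B}, the set $f_L(B(z_j,L^\eta))$ has area $\asymp s_j^2$, and $s_j\ge L^{-C}$ for some constant $C$. These sets overlap $O(L^{2\eta})$ times. Therefore
\[ \sum_j\frac{s_j^4}{(s_j+D_j(z))^2}\lesssim S^2L^{2\eta}\int_{|w|\lesssim L}\frac{dA}{(L^{-C}+|w|)^2}\lesssim S^2L^{2\eta}\log L . \]
The failure of $\mathcal G$ contributes negligibly to \eqref{ES}. So w.o.p.\ $|X_z-\E X_z|\lesssim L^{2\eta}S$ for all integer $z$, and then for all $z$, since $f_L$ varies by at most $S$ over unit distances.

The event $\mathcal G$ is translation invariant. Hence $\E X_z$ is additive in $z$, and being locally bounded it is linear:
\[ \E X_{x+iy}=\mathbb P(\mathcal G)\,x+\tau_0\,y,\qquad\tau_0=\E[\tau\mathbf 1_{\mathcal G}] . \]
Taking $z=iL$ shows that $\tau=\tau_0+O(L^{2\eta-1}S)$ w.o.p. A quarter turn shows that $\tau$ and $-1/\tau$ have the same law. As $\tau$ stays in a compact subset of the upper half plane, $\tau_0=i+O(L^{2\eta-1}S)$.\qed

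\medskip
By items 1 and 2 we may take $S=O(L^{1-\alpha(1-\eta)})$. With $\eta$ small, the claim gives a universal $\gamma\in(0,1)$ such that, w.o.p., the error $f_L(z)-f_L(0)-z$ and all radii are at most $L^{1-\gamma}$.

We now improve $S$. Let $z\in\mathbb Z^2$ and $L^\eta\le R\le L$, and form the torus of side $R$ from the points in the square centered at $z$. W.o.p.\ its triangulation agrees with that of the larger torus on $B(z,R/4)$, and $f_R$ obeys the bounds just obtained. Consider $G=f_L\circ f_R^{-1}$ on a ball of radius $R/10$ about $f_R(z)$. By item 3, $e^u\asymp d_{f_L}(z,R)/R$ there. After rescaling the second packing, Theorem \ref{A} applies with $\delta\lesssim1$ and $\theta\lesssim R^{-\gamma}$. So on the ball of half the radius $G$ is within $O(R^{-\gamma/2}d_{f_L}(z,R))$ of its Cauchy integral. The latter is holomorphic and has oscillation $O(d_{f_L}(z,R))$. Cauchy's estimate for its derivative yields
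\[ d_{f_L}(z,R^{1-\gamma/4})\lesssim R^{-\gamma/4}\,d_{f_L}(z,R). \]

We iterate this from $R=L$, where $d_{f_L}(z,L)\asymp L$, until $R$ falls below $L^{2\eta}$. The number of steps is bounded in terms of $\eta$, so only a constant factor is lost. Thus $\mathcal G$ holds w.o.p.\ with $S=O(L^{2\eta})$, and the claim completes the proof.
\end{proof}

\begin{lemma}\label{local}
Let $R\le L\le R^2$, and form the torus of side $R$ from a square centered at $z_0$ in the torus of side $L$. W.o.p., in $B(z_0,R/100)$ the radii of the two packings agree up to a factor $1+O(R^{\eta-1})$, and
\[ (f_L-f_R)(z)-(f_L-f_R)(z_0)=O\big(R^{\eta-1}(1+|z-z_0|)\big). \]
\end{lemma}

\begin{proof}
By Proposition \ref{torus}, $G=f_L\circ f_R^{-1}$ is within $O(R^\eta)$ of a translation on a ball of radius $R/10$ about $f_R(z_0)$. By item 3, $u$ is bounded there. Theorem \ref{A}, with $b=1$ and $\theta,\delta\lesssim R^{\eta-1}$, gives $|\db G|+|u|\lesssim R^{\eta-1}$ on the ball of half the radius.

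On that ball write $G-\mathrm{id}$ as the Cauchy transform of $\db G$ plus a holomorphic function. The Cauchy transform is $O(R^\eta)$, and its increments over a distance $t$ are $O(R^{\eta-1}(1+t)\log R)$. The holomorphic part consequently has oscillation $O(R^\eta)$, so its derivative is $O(R^{\eta-1})$ on the ball of radius $R/40$.
\end{proof}

\begin{prop}\label{plane}
Part (i) of the Main Theorem holds. Moreover, for the torus of side $L$ centered at $0$, w.o.p.
\begin{equation}\label{ffL}
|f(z)-f_L(z)+f_L(0)|\lesssim L^{\eta-1}(1+|z|)\qquad\text{for }|z|\le L/100 .
\end{equation}
\end{prop}

\begin{proof}
The errors in Lemma \ref{local} are summable along dyadic $L$. By Borel--Cantelli the maps $f_L-f_L(0)$ converge locally uniformly along this sequence, and each radius has a positive limit. The limit is a packing with nerve $\T$, and summing the errors gives \eqref{ffL}. Taking $L\approx R^2$ and using Proposition \ref{torus} gives the bound in (i). Hence $f(z)/z\to1$ almost surely, the carrier is $\C$, and uniqueness follows from rigidity.
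\end{proof}

\subsection{The Gaussian Limit}

Let $a_j^R$ be the residue $\frac i2R^2(\tau^{(j)}-\tau)$ on the torus of side $R$ centered at $z_j$. We set it to zero if it is undefined or exceeds $R$ in modulus. By Lemma \ref{pole} and Proposition \ref{torus}, w.o.p.\ $|a_j^L|\le L^\eta$ and, for $z-z_j\in[-\frac34L,\frac34L]^2$,
\begin{equation}\label{exp}
f_L^{(j)}(z)-f_L(z)=\frac{a_j^L}{\pi(z-z_j)}+e(z)+O\big(L^\eta|z-z_j|^{-1-c}\big).
\end{equation}
Here $e$ has oscillation $O(L^{\eta-2}t)$ on discs of radius $t\ge1$.

\begin{lemma}\label{res}
For $R\le L$ we have $\|a_j^L-a_j^R\|_2\lesssim R^{-c}$. In particular $a_j^R$ converges in $L^2$ to a limit $a_j$.
\end{lemma}

\begin{proof}
Suppose first that $L\le R^2$, and let $t=R^{1/4}$. Take the difference of \eqref{exp} at the points $z_j\pm t$, on each of the two tori. By Lemma \ref{local}, applied before and after resampling, the two left sides differ by $O(R^{\eta-1}t)$. Hence w.o.p.
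\[ |a_j^L-a_j^R|\lesssim R^\eta\,(t^{-c}+t^2/R). \]
For general $L$, sum this along the scales $R,R^2,R^4,\dots$.
\end{proof}

\begin{prop}\label{clt}
Part (ii) of the Main Theorem holds with some $\sigma\in[0,\infty)$.
\end{prop}

\begin{proof}
Take $L\approx s^2$. By \eqref{ffL} and $\int\phi=0$, we may replace $f$ by $f_L$ in $Y_s(\phi)$. We also multiply by the indicator of the translation invariant event that $R_*\le L^\eta$ everywhere and that the bound of Proposition \ref{torus} holds about every base point. Call the result $Y$. By linearity of the mean, as in that proposition, $\E Y=O(sL^{\eta-1})\to0$.

Put
\[ \chi(y)=\frac1\pi\int\frac{\phi(x)}{x-y}\,dA(x), \]
a smooth function that is $O(|y|^{-2})$ at infinity. Integrating \eqref{exp} against $\phi(z/s)s^{-2}$, we find that w.o.p.
\begin{equation}\label{inc}
Y^{(j)}-Y=s^{-1}\chi(z_j/s)\,a_j^L+O\big(L^\eta(s+|z_j|)^{-1-c}+sL^{\eta-2}\big).
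\end{equation}
Here the tori about $z_j$ are cut from the periodic configuration. The exceptional events are negligible in $L^2$, and the squares of the error terms have a sum which tends to zero.

Order the cells lexicographically, and let $\mathcal F_j$ be generated by the cells up to the $j$th. Then
\[ Y-\E Y=\sum_j\E[Y-Y^{(j)}\mid\mathcal F_j] \]
is a sum of martingale differences. For fixed $R$ let $\xi_j^R=\E[a_j^R\mid\mathcal F_j]$. These are martingale differences too, because $a_j^R$ changes sign when the cell and its copy are exchanged. By orthogonality, \eqref{inc} and Lemma \ref{res},
\[ \limsup_{s\to\infty}\Big\|\,Y+\sum_js^{-1}\chi(z_j/s)\,\xi_j^R\Big\|_2\lesssim R^{-c}. \]
The cells within $R$ of the boundary of the square contribute nothing in the limit, by the decay of $\chi$. Over the remaining cells, $\xi^R$ is a bounded, stationary, uncorrelated field with finite range of dependence. The central limit theorem for such fields applies as $s\to\infty$. Then we let $R\to\infty$. It follows that $Y$ converges in law, together with its second moments, to a centered Gaussian with
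\[ \E|Y|^2=\sigma_0^2\int|\chi|^2,\qquad\E Y^2=\varsigma\int\chi^2, \]
where $\sigma_0^2=\lim\E|\xi_0^R|^2$ and $\varsigma=\lim\E(\xi_0^R)^2$.

By the uniqueness in part (i), $e^{i\vartheta}f(e^{-i\vartheta}z)$ has the law of $f$. Thus replacing $\phi(x)$ by $\phi(e^{i\vartheta}x)$ multiplies $Y_s(\phi)$ in law by $e^{-i\vartheta}$. The same replacement multiplies $\int\chi^2$ by $e^{2i\vartheta}$. Choosing $\phi$ to be $\db$ of a nonzero real test function, so that $\int\chi^2\neq0$, we conclude that $\varsigma=0$. Finally, by Plancherel's theorem, $\int|\chi|^2$ is $2/\pi$ times the double integral in (ii).
\end{proof}

\begin{prop}\label{pos}
$\sigma>0$.
\end{prop}

\begin{proof}
Suppose that $\sigma=0$. Divide the square into blocks $Q$ of $n\times n$ cells, with $n$ odd and fixed, and let $j$ be the central cell of $Q$. By independence,
\[ \Var Y\ge\sum_Q\Var\big(\E[Y\mid\omega_Q]\big)\ge\frac12\sum_Q\E\big|\E[Y^{(j)}-Y\mid\omega_Q,\omega_j']\big|^2 . \]
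Letting $s\to\infty$ and using \eqref{inc}, we get $\E[a_0\mid\omega_Q,\omega_0']=0$ for the block centered at $0$. Letting $n\to\infty$ gives $a_0=0$ almost surely. The quantity $\frac i2L^2(\tau'-\tau)$ is additive under successive changes. It therefore tends to zero in probability, as $L\to\infty$, when any fixed finite set of cells is resampled. We exhibit a change for which this fails.

Let $A(z)=z+\bar z/10$. Let $\Lambda$ be the preimage under $A$ of an equilateral lattice of spacing $\frac12$, placed so as to avoid the boundaries of cells. Its triangles are acute. Resample all the cells meeting $B(0,m)$, and condition on the new points in these cells being a small perturbation of $\Lambda$. This event has positive probability. In the bulk of the ball, the new Delaunay triangulation is that of $\Lambda$.

Now let $m\to\infty$, with $L=L(m)$ growing rapidly, and normalize the old and new maps by $f_L(0)=f_L'(0)=0$. By the above, Proposition \ref{plane} and item 1 of Theorem \ref{B}, we can choose realizations for which
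\begin{itemize}
\item[$\circ$] the residue is at most $1$ in modulus;
\item[$\circ$] $f_L(mx)/m\to x$ locally uniformly;
\item[$\circ$] both regularity scales are at most $m^{1/2}+|z|^{1/2}$.
\end{itemize}
Lemma \ref{pole} applies with $R_0=2m$ and $s_0\asymp m$. By item 2, $f_L'(mx)/m$ converges locally uniformly along a subsequence to a continuous map $F$. By the lemma,
\[ F(x)=x+\mathrm{const}+O(|x|^{-1-c})\qquad\text{as }x\to\infty . \]

On small balls outside the closed unit disc, compare the new packing with the old one. On small balls inside the disc, compare it with the regular hexagonal packing, whose map is $A+O(1)$. In both cases item 3 and Theorem \ref{A} apply, with $\theta\to0$. So $F$ is holomorphic outside the disc, and is a holomorphic function of $A(x)$ inside it.

Let $F_0$ be the homeomorphism equal to $A(x)$ for $|x|\le1$ and to $x+1/(10x)$ for $|x|\ge1$. Then $F\circ F_0^{-1}$ is continuous and holomorphic off an ellipse, hence entire. At infinity it equals $y+\mathrm{const}-1/(10y)+o(1/|y|)$. This contradicts Liouville's theorem.
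\end{proof}

\subsection{Return to the Domain}

\begin{prop}\label{dom}
Part (iii) of the Main Theorem holds.
\end{prop}

\begin{proof}
We pass to intensity $\lambda$ and put $\varepsilon=\lambda^{-1/2+\eta}$. Let $f$ be the rescaled map of part (i). W.o.p., throughout a neighborhood of $\overline\Omega$, the displacement $|f(z)-z|$, the radii and the regularity scale are all at most $\varepsilon$. It is thus enough to compare the transition map $G=f_\Omega\circ f^{-1}$ with $H$.

Write $D(w)=\dist(w,\partial\Omega)$, and let $\Omega_t$ be the component of $\{w\in\Omega:D(w)>t\}$ containing $o$. For $t\ge C\varepsilon$, with $C$ large, $G$ is defined near $\overline{\Omega_t}$. Let $w\in\overline{\Omega_t}$. By items 2 and 3 of Theorem \ref{B}, $u$ has bounded oscillation on $B(w,cD(w))$. Since the image of this ball lies in $\mathbb D$, the same items give
\begin{equation}\label{up}
e^u\lesssim(1-|G(w)|)/D(w)
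\end{equation}
there. After rescaling, Theorem \ref{A} applies on this ball with $\delta\lesssim1$ and $\theta\asymp\varepsilon/D(w)$. Define the holomorphic function
\[ F(x)=G(x)-\frac1\pi\int_{\Omega_t}\frac{\db G(y)}{x-y}\,dA(y),\qquad x\in\Omega_t . \]
This is the Cauchy--integral extension of the boundary values of $G$.

\medskip
\noindent\textbf{Claim.} For a suitable $t$ tending to zero, $|F-G|\lesssim\kappa$ on $\overline{\Omega_t}$, and $1-|G|\lesssim\kappa$ and $1-|H|\lesssim\kappa$ on $\partial\Omega_t$. Here $\kappa=\varepsilon^c$ in general, and $\kappa=\varepsilon\log^3(1/\varepsilon)$ if $\partial\Omega$ is $C^2$.

\medskip
\noindent\emph{Proof of Claim.} In general take $t=\varepsilon^{1/10}$. Cover $\Omega_t$ by $O(t^{-2})$ balls as above. By \eqref{ker} and \eqref{up}, each contributes $O((\varepsilon/t)^{1/2})$ to $F-G$, for a total of $O(\varepsilon^{1/4})$. On $\partial\Omega_t$ we have $1-|G|\lesssim t^\alpha$ by item 4, and $1-|H|\lesssim t^{1/2}$ by Koebe's theorem.

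If $\partial\Omega$ is $C^2$, take $t=C\varepsilon$. Then $1-|H|\lesssim D$, and we prove the same for $G$. Let $w\in\overline{\Omega_t}$ be near the boundary. Take an exterior disc of fixed radius touching $\partial\Omega$ at the point nearest to $w$, and shrink it by $O(\varepsilon)$ so that it avoids the first packing of $\T_\Omega$. In its complement, a disc of the triangle at $w$ has hyperbolic radius
\[ \frac{r_v}{D}\,\big(1+O(D+\varepsilon/D)\big),\qquad D=D(w). \]
By the Schwarz--Pick lemma, the corresponding disc in $\mathbb D$ has at least this hyperbolic radius. By \eqref{up}, the latter radius is $2r_v'(1-|G(w)|^2)^{-1}(1+O(\varepsilon/D))$. The smallest stretching factor of $G$ on a triangle is at least the minimum of $e^u$ over its vertices (see \S\ref{trans}). So, measured in the hyperbolic metric of $\mathbb D$, the map $G$ stretches lengths at $w$ by at least $D^{-1}(1-O(D+\varepsilon/D))$.

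The preimage of the segment $[0,G(w)]$, followed from its start, crosses all levels of $D$ between a fixed constant and $D(w)$. Integrating, the segment has hyperbolic length at least $\log(1/D(w))-O(1)$. Hence $1-|G|\lesssim D$, and $e^u\lesssim1$ by \eqref{up}.

Finally, cover $\Omega_t$ by Whitney balls. By \eqref{ker}, a ball of radius $s$ at distance $y$ from $x$ contributes $O(\varepsilon\sqrt{\log(1/\varepsilon)}\,s/(s+y))$ to $F(x)-G(x)$. There are $O(1+y/s)$ balls of each dyadic size within distance $y$ of $x$, and summing proves the claim.\qed

\medskip
The orientation preserving homeomorphism $G$ vanishes within $O(\varepsilon)$ of $o$, so $|F(o)|\lesssim\kappa$. On $\partial\Omega_t$ we have $|F-F(o)-G|<|G|$. By Rouch\'e's theorem, in its form for the topological degree, $o$ is the only zero of $F-F(o)$ in $\Omega_t$ and is simple. Thus $\log|(F-F(o))/H|$ is harmonic in $\Omega_t$. It is $O(\kappa)$ on the boundary, hence everywhere. On compact subsets of $\Omega$, interior gradient estimates give $(F-F(o))/H=e^{i\vartheta}+O(\kappa)$ for some $\vartheta$. Therefore $f_\Omega=G\circ f=e^{i\vartheta}H+O(\kappa)$ on $\mathcal K$.
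\end{proof}

\noindent\emph{Proof of the Main Theorem.} Part (i) is Proposition \ref{plane}. Part (ii) follows from Propositions \ref{clt} and \ref{pos}, and part (iii) is Proposition \ref{dom}.\qed

\section{Approximate Holomorphicity}\label{hol}

In this section we prove Theorem \ref{A}. No assumption is made on degrees or on ratios of adjacent radii.

\subsection{The Transition Map}\label{trans}

We work in the carrier of the first packing. An edge $e=vv'$ has length $|e|=r_v+r_{v'}$. Its dual edge $e^*$ joins the incenters of the adjacent triangles $T,T'$ and has length $q_T+q_{T'}$. The segments $e$ and $e^*$ are the perpendicular diagonals of a quadrilateral made of four of our right triangles, and these quadrilaterals have disjoint interiors. Put $c_e=|e^*|/|e|$, and write $\nabla_eu$ for the difference of $u$ along $e$.

For three tangent discs, $q_T^2=r_1r_2r_3/(r_1+r_2+r_3)$. The derivatives of $\log q_T$ with respect to the $\log r_i$ are positive and sum to one. Hence $u_T=\log(q_T'/q_T)$ lies between the extreme values of $u$ on $T$.

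The angle at the first center is $2\arctan(q_T/r_1)$. It is invariant under scaling, and its derivative with respect to $\log r_2$ is $q_T/(r_1+r_2)$. Interpolate the radii as $r_ve^{tu_v}$, $0\le t\le1$. At an interior vertex the angles sum to $2\pi$ both for $t=0$ and for $t=1$. Therefore
\begin{equation}\label{harm}
\sum_{v'\sim v}\bar c_{vv'}\,(u_{v'}-u_v)=0,
\end{equation}
where $\bar c_e>0$ is the average of $c_e$ over $t$. Where $|u|\le M$ we have $\bar c_e\asymp c_e$.

On the right triangle with legs $r_v$ and $q_T$, the map $G$ stretches the legs by $e^{u_v}$ and $e^{u_T}$. Thus
\begin{equation}\label{sing}
|\partial G|=\tfrac12(e^{u_v}+e^{u_T}),\qquad|\db G|=\tfrac12|e^{u_v}-e^{u_T}|\lesssim\osc_Tu .
\end{equation}
In particular $G$ is Lipschitz, which gives the last assertion of Theorem \ref{A}. If the radii are at most $\theta s$, the area of $T$ is at most $3\theta s\,q_T$, while $c_e\ge q_T/(2\theta s)$ on its edges. So
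\begin{equation}\label{L2}
\int_T|\db G|^2\lesssim\operatorname{area}(T)\,(\osc_Tu)^2\lesssim\theta^2s^2\sum_{e\subset T}c_e(\nabla_eu)^2 .
\end{equation}

\subsection{Cauchy Integral Estimate}

\noindent\emph{Proof of Theorem \ref{A}.} By scaling let $s=1$, and write $B_t=B(w,t)$. We may assume that $\theta$ is small in terms of $k$, since otherwise $\delta\gtrsim1$ and the statements follow from the Lipschitz bound. Put
\[ \mathcal E(t)=\sum c_e(\nabla_eu)^2,\qquad I(t)=\int_{B_t}|\partial G-b|^2 , \]
where the sum is over the edges of triangles meeting $B_t$.

\medskip
\noindent\textbf{Claim.} $\mathcal E(1.5)+I(1.5)\lesssim\delta^2$.

\medskip
\noindent\emph{Proof of Claim.} Let $h=1/(20k+20)$. Let $\bar u$ be the point of $[-M,M]$ nearest to $\log|b|$, and put $g=u-\bar u$. Take a Lipschitz cutoff $\zeta$ equal to one on $B_{t+h/2}$ and to zero outside $B_{t+h}$, and evaluate it at the centers. Testing \eqref{harm} against $\zeta^2g$ gives
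\[ \sum_e\bar c_e\big(\nabla_e(\zeta g)\big)^2=\sum_{e=vv'}\bar c_e\,g_vg_{v'}(\nabla_e\zeta)^2 . \]
Now $c_e(\nabla_e\zeta)^2\lesssim|e||e^*|$, which is twice the area of the quadrilateral of $e$. Since $g$ is bounded, we get first $\mathcal E(1.9)\lesssim1$. Moreover, on the part of this quadrilateral in a triangle $T$, \eqref{sing} shows that $|g_v|$ and $|g_{v'}|$ are both $\lesssim|\partial G-b|+\osc_Tu$. By \eqref{L2},
\[ \mathcal E(t)\lesssim I(t+2h)+\theta^2\mathcal E(t+2h). \]

On the other hand, $\int|\partial\Psi|^2=\int|\db\Psi|^2$ for every compactly supported Lipschitz function $\Psi$. Applying this to $\Psi=\zeta\cdot(G-bx-b_0)$ and using \eqref{L2},
\[ I(t)\lesssim\theta^2\mathcal E(t+h)+\delta^2 . \]
Together these give $\mathcal E(t)\lesssim\theta^2\mathcal E(t+3h)+\delta^2$. After $k$ iterations, $\mathcal E(1.7)\lesssim\theta^{2k}+\delta^2\lesssim\delta^2$, and the bound on $I$ follows.\qed

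\medskip
We turn to the pointwise bounds. The dual edges cut the carrier into polygons, one for each vertex. The circle $\partial B_t$ passes through a closed chain of these. The oscillation of $u$ on the chain is at most the sum of $|\nabla_eu|$ over those $e$ for which $e^*$ meets the circle. The average of this sum over $t\in(1.1,1.2)$ is
\[ \lesssim\sum|e^*||\nabla_eu|\le\mathcal E(1.5)^{1/2}\Big(\sum|e||e^*|\Big)^{1/2}\lesssim\delta . \]
By the maximum principle, $u$ has oscillation $O(\delta)$ on the triangles meeting $B_1$. Then \eqref{sing} gives $|\db G|\lesssim\delta$, and together with the bound on $I$ it gives $\big|e^u-|b|\big|\lesssim\delta$.

Finally, \eqref{L2} and the claim give $\|\db G\|_{L^2(B_1)}\lesssim\theta\delta$. In \eqref{ker}, use the pointwise bound where $|x-y|\le\theta$ and the Cauchy--Schwarz inequality elsewhere.\qed

\section{Ring Systems}\label{rings}

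It remains to prove Theorem \ref{B}. The rings are the chains of triangles met by concentric circles. Their shapes in the packing are not known in advance, and we control them by comparing lengths with areas.

\subsection{The Regularity Scale}

We prove item 1, for any given $c_0>0$. Fix a large $t$. Except with probability $O(e^{-c\sqrt t})$, no disc of radius $t^{1/4}$ centered in $B(z,4t)$ is empty. In that case $\ell_v\le4t^{1/4}$ for all vertices whose stars meet $B(z,3t)$.

Let $Z_j$ be the sum of $\min(\ell_v,4t^{1/4})^2$ over the vertices in the $j$th cell. It depends only on the points within distance $O(t^{1/4})$ of the cell. Its moments are bounded uniformly, because empty discs of radius $x$ have probability $O(e^{-cx^2})$ and the number of points in a cell has all moments. The $O(t^2)$ relevant variables $Z_j$ split into $O(t^{1/2})$ families of independent variables. By Rosenthal's inequality, their sum differs from its mean by $O(t^{5/4})$ in every $L^p$. The mean is $O(t^2)$, with a universal constant.

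A union bound over dyadic $t$ gives the assertion. On the torus, radii larger than $L/100$ are reduced to $L/100$ by covering and periodicity. The argument is unchanged if some cells carry between one and twenty points.

\subsection{Interior Rings}

Write $d=d_f$. Let $R\ge R_*(z)$, and suppose that the nerve contains $B(z,100R)$.

\begin{lemma}\label{ring}
Let $E,E'\subset B(z,30R)$ be continua. Suppose that both meet every circle $\partial B(p,x)$ with $x$ in an interval of length at least $R/2$, and that these circles lie in $B(z,30R)$. If $f(E)\subset\overline{B(w,a)}$ and $f(E')\cap B(w,b)=\emptyset$, then $b\lesssim a$.
\end{lemma}

\begin{proof}
Suppose that $\Lambda=\log(b/a)>0$. For each disc of the packing, let $m_v$ be the length of the range of $\log|\cdot-w|$ on its intersection with the annulus $\{a<|\cdot-w|<b\}$. Any subinterval of this range is the range of a smaller disc contained in the given one. Dividing the range into pieces of length at most one, we see that the integral of $|\cdot-w|^{-2}$ over the intersection is $\gtrsim\min(m_v,m_v^2)$. As the discs have disjoint interiors,
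\[ \sum_v\min(m_v,m_v^2)\lesssim\Lambda . \]

Consider the triangles met by one of the circles. The discs at their vertices form a connected set. One of these triangles meets $E$, and since $E$ is larger than the triangle it meets one of its edges. So one of the discs meets $f(E)$, and similarly one meets $f(E')$. The sum of $m_v$ over these discs is therefore at least $\Lambda$.

Choose $x$ uniformly in the interval. A given vertex is involved with probability at most $2\ell_v/R$. Hence
\[ \Lambda\lesssim\sum_{m_v\le1}\frac{m_v\ell_v}{R}+\sum_{m_v>1}\frac{m_v\ell_v}{R}\lesssim(C_0\Lambda)^{1/2}+c_0\Lambda, \]
with absolute constants. For $c_0$ small this bounds $\Lambda$.
\end{proof}

\noindent\emph{Proof of item 2.} Let $|y-z|\le2R$ and $R/2\le t\le2R$. We show that
\begin{equation}\label{qs}
d(y,2t)\lesssim d(y,t),\qquad f(B(y,2t))\supset B(f(y),c\,d(y,t)).
\end{equation}
For $x\in\overline{B(y,2t)}$, consider the ray from $f(x)$ pointing away from $f(y)$. Let $E'(x)$ be its preimage, followed until it first leaves $B(y,10t)$. We apply Lemma \ref{ring} twice, with $w=f(y)$.

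For the first assertion, choose $x\in\partial B(y,2t)$ realizing $d(y,2t)$. Take $E=\overline{B(y,t)}$, $E'=E'(x)$, and the circles about $x$ with radii in $(t,3t)$.

For the second, choose $x\in\partial B(y,t)$ realizing $d(y,t)$. Let $E$ be the preimage of a shortest segment from $f(y)$ to $f(\partial B(y,2t))$. Take $E'=E'(x)$ and the circles about $y$ with radii in $(t,2t)$.

The statements of item 2 follow directly from \eqref{qs}, except for the upper bound on $d(z,R)/d(z,R')$. For this, note that by \eqref{qs} the area of $f(B(z,R))$ is $\asymp d(z,R)^2$. If $|y-z|=2R$, the area of $f(B(y,R))$ is $\gtrsim d(y,4R)^2\gtrsim d(z,R)^2$. The two balls are disjoint and lie in $B(z,3R)$. So the area of $f(B(z,R))$ grows by a factor of at least $1+c$ whenever $R$ is tripled, and the power bound follows by iteration.\qed

\medskip
\noindent\emph{Proof of item 3.} By item 2 there is $s\asymp d_f(z,R)$ with $B(f(z),2s)\subset f(B(z,R))$. If $C_1$ is large, item 2 also places the disc of $v$ inside $B(f(z),s)$. Apply the Schwarz--Pick lemma with $D=B(f(z),2s)$. The relevant discs and interstices of the second packing lie in $f'(B(z,2R))$, so we may take $D'$ of radius $O(d_{f'}(z,R))$. This gives $r'_v/d_{f'}(z,R)\lesssim r_v/s$. Exchanging the two packings gives the reverse inequality.\qed

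\subsection{Rings at the Boundary}

\noindent\emph{Proof of item 4.} We may assume that $t$ is small. Put $w=f_\Omega(z)$ and $a=1-|w|$, and let $t_0=\dist(o,\partial\Omega)/4$. For $x\in(4t,t_0)$, the circle $\partial B(z,x)$ meets $\partial\Omega$. Hence, for all but finitely many $x$, one of its arcs is a crosscut of $\T_\Omega$ separating $z$ from $v_o$.

Let $\Gamma_x$ be the union of the discs, in the packing of $\mathbb D$, at the vertices of the triangles met by this arc. It is connected. The image of the arc can be continued to $\partial\mathbb D$ at both ends inside boundary discs. This gives a curve which lies in the convex hull of $\Gamma_x$, has its ends on $\partial\mathbb D$, and separates $w$ from $0$. The part of $\mathbb D$ cut off from $0$ has diameter $\lesssim\operatorname{diam}\Gamma_x$. Therefore
\[ a+\max_{y\in\Gamma_x}|y-w|\lesssim\operatorname{diam}\Gamma_x . \]

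Let $D_v$ be the distance from $w$ to the disc of $v$, and put $m_v=\min\big(1,r_v/(a+D_v)\big)$. By the last display, the sum of $m_v$ over the discs of $\Gamma_x$ is $\gtrsim1$. Each disc contributes $\gtrsim m_v^2$ to the integral of $(a+|\cdot-w|)^{-2}$ over $\mathbb D$, so $\sum_vm_v^2\lesssim\log(2/a)$.

Now integrate over $x$ with respect to $dx/x$. The vertex $v$ is involved for a set of measure $O(\ell_v/|v-z|)$. By the definition of the regularity scale, each dyadic annulus about $z$ contributes $O(1)$ to $\sum\ell_v^2/|v-z|^2$. The Cauchy--Schwarz inequality gives
\[ \log\frac{t_0}{4t}\lesssim\sum_v\frac{m_v\ell_v}{|v-z|}\lesssim\Big(\log\frac2a\Big)^{1/2}\Big(\log\frac{t_0}{t}\Big)^{1/2}, \]
with universal constants. Hence $a\lesssim t^\alpha$, after decreasing $\alpha$ if necessary.\qed

\end{document}
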